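\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\txi}{\tilde\xi}
\newcommand{\Car}{\mathsf C}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\length}{length}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
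\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Degeneration of the $p$-adic vanishing cycles spectral sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spectral sequence of $p$-adic vanishing cycles of a proper semistable scheme degenerates up to finite groups if and only if the special fiber is Hodge--Witt. There is no restriction on $p$, on the dimension or on the ramification. The finite groups vanish when log crystalline cohomology is torsion-free. We then determine the filtration that the spectral sequence puts on $p$-adic \'etale cohomology in the Hodge--Witt case.
\end{abstract}

\maketitle

\section{Introduction}

Fix a complete discrete valuation field $K$ of characteristic $0$ whose residue field is perfect of characteristic $p$. Write $e$ for its absolute ramification index, $C$ for the completion of $\ol K$, and $k$ for the residue field of $C$. Let $X$ be a proper flat $\cO_K$-scheme with semistable (for instance, good) reduction, and let $Y=X\otimes k$, with its log structure. The vanishing cycles of $X$ give a spectral sequence
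\begin{equation}\label{eq:ss}
E_2^{a,b}(m)=H^a(Y,R^b\psi\,\Z/p^m)\ \Longrightarrow\ H^{a+b}(X_{\ol K},\Z/p^m).
\end{equation}
The abutment is finite, but the $E_2$-terms can be infinite. Bloch--Kato \cite[\S9]{BK} showed that \eqref{eq:ss} degenerates up to bounded torsion when $X$ is smooth and $Y$ is ordinary, and Hyodo extended this to ordinary semistable reduction \cite{Hyodo,Il94}. Kato \cite{Kato87} went beyond the ordinary case and tied degeneration to the Hodge--Witt property of $Y$. His method rests on the integral theory of Fontaine--Messing, so it concerns smooth schemes whose dimension is small compared with $p$. To our knowledge, the problem of deciding when \eqref{eq:ss} degenerates has remained open outside this range. The purpose of this article is to solve it, with a criterion of the shape found by Kato.

Recall that $Y$ is \emph{Hodge--Witt} if all the groups $H^a(Y,W\omega^b)$ are finitely generated over $W(k)$, where $W\omega^\bullet$ is the log de Rham--Witt complex of \cite{HK}.

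\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item $Y$ is Hodge--Witt.
\item For some $m\ge1$, every differential in \eqref{eq:ss} has finite image.
\item All the groups $E_2^{a,b}(m)$ are finite, and the images of the differentials have order bounded independently of $m$.
\end{enumerate}
\end{theorem}

Finite differentials do occur, even for ordinary $Y$ (Example \ref{ex:BMS}). They can only come from a discrepancy between \'etale and crystalline torsion. Write $H^n_{\mathrm{crys}}$ for log crystalline cohomology.

\begin{theorem}\label{thm:exact}
Let $m\ge 1$, and assume that
\begin{equation}\label{eq:length}
\length H^n_{\mathrm{crys}}(Y/W_m(k))=\length H^n(X_{\ol K},\Z/p^m)\quad\text{for all }n.
\end{equation}
Then \eqref{eq:ss} degenerates at $E_2$ if and only if $Y$ is Hodge--Witt. The assumption holds for every $m$ if $H^*_{\mathrm{crys}}(Y/W(k))$ is torsion-free, and also if $X$ is smooth and $e\cdot\dim Y<p-1$.
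\end{theorem}

The Hodge--Witt abelian varieties and K3 surfaces are known (\cite[\S6.3]{Il83}, \cite[II.7.2]{Il79}), so we obtain the following for all $p$, $K$ and $m$.

\begin{corollary}
For an abelian scheme of relative dimension $g$, \eqref{eq:ss} degenerates at $E_2$ if and only if $Y$ has $p$-rank at least $g-1$. For a smooth family of K3 surfaces, it degenerates at $E_2$ if and only if $Y$ has finite height.
\end{corollary}

In the ordinary case, the graded pieces of the abutment filtration are Tate twists of unramified representations. To state the Hodge--Witt analogue, put $H=H^n(X_{\ol K},\Q_p)$ and let $\Fil_jH$ be the image of $\bigl(\varprojlim_m H^n(Y,\tau^{\le j}R\psi\,\Z/p^m)\bigr)[1/p]$. By \emph{Hodge weights} we mean the jumps of the filtration on $D_{\mathrm{dR}}$, so that $\Q_p(-1)$ has Hodge weight $1$ and slope $1$.

\begin{theorem}\label{thm:fil}
Suppose that $Y$ is Hodge--Witt. Then $D_{\mathrm{st}}(\Fil_jH)$ is the part of $D_{\mathrm{st}}(H)$ of slope $\le j$, and the Hodge weights of $\gr_jH$ lie in $\{j-1,j\}$. If $X$ is smooth, then $(\gr_jH)(j)$ is the rational Tate module of a $p$-divisible group over $\cO_K$.
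\end{theorem}

Here is an outline of the proofs. The complex $R\Gamma(Y,\tau^{\le j}R\psi\,\Z/p)$ is the fiber of the difference of two maps between perfect complexes over $\cO_C^\flat$, one linear and one Frobenius-semilinear. It is therefore a finite complex of groups $(\cO_C^\flat)^r$ whose differentials are additive polynomials. Reducing these polynomials to $k$ gives the cohomology of the logarithmic forms $\omega^j_{\log}$ on $Y$, and the finiteness of that cohomology for all $j$ characterizes the Hodge--Witt property. The main point is a Nakayama lemma for complexes of additive polynomials (Proposition \ref{prop:nakayama}): finiteness of cohomology passes in both directions between $\cO_C^\flat$ and $k$. This replaces Fontaine--Laffaille theory, and it is why no bound on dimension or ramification appears. Finiteness then forces the cohomology of $\tau^{\le j}R\psi$ to inject into $\Ainf$-cohomology (Proposition \ref{prop:inject}), which controls the differentials.

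\begin{remark}[Sources of the tools]
We use the semistable $\Ainf$-cohomology of \v{C}esnavi\v{c}ius--Koshikawa \cite{CK} throughout. For smooth $X$, the description of $\tau^{\le j}R\psi$ by Frobenius fixed points is due to Bhatt--Morrow--Scholze \cite[Theorem 10.1]{BMS2}; see also \cite{Morrow}. For semistable $X$ there is a version up to bounded torsion in \cite{CN}, and the Nygaard filtration is studied in \cite{Bosco}. We need the integral statement, so we prove it in Section \ref{sec:fixed}. The relation between the Hodge--Witt property and logarithmic forms goes back to Illusie--Raynaud \cite{IR}, whose theory was extended to log schemes by Lorenzon \cite{Lorenzon}. The count of ranks and degrees in Section \ref{sec:fil} is of the kind used in \cite[\S5.2]{CN}.
\end{remark}

\subsection*{Notations}
We write $O=\cO_C^\flat$, $\fm$ for its maximal ideal, and $\Ainf=W(O)$. Fix a compatible system $\epsilon\in O$ of primitive $p$-power roots of unity and put
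\[
\mu=[\epsilon]-1,\qquad \xi=\mu/\varphi^{-1}(\mu),\qquad \txi=\varphi(\xi),\qquad t=\log[\epsilon].
\]
For a complex $L$ without $f$-torsion, $(\eta_fL)^i=\{x\in f^iL^i:\partial x\in f^{i+1}L^{i+1}\}$. Quotients of objects of a derived category are derived. Sheaves on $Y$ are \'etale sheaves. The log de Rham complex of $Y$ is $(\omega^\bullet,d)$, its cycles and boundaries are $Z\omega^i$ and $B\omega^i$, and $\Car^{-1}\colon\omega^i\xrightarrow{\sim} Z\omega^i/B\omega^i$ is the inverse Cartier isomorphism \cite[4.12]{Kato89}. On a local basis of forms $d\log t_I$ it raises coefficients to the $p$-th power. Hence $\Car^{-1}-1\colon\omega^i\to\omega^i/B\omega^i$ is surjective. Its kernel is denoted by $\omega^i_{\log}$.

\section{Vanishing cycles as Frobenius fixed points}\label{sec:fixed}

In this section we describe $\tau^{\le j}R\psi\,\Z/p^m$ through the Nygaard filtration, and we compute the reduction of this description to $k$.

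\subsection{$\Ainf$-cohomology modulo $p^m$}

Let $\fX$ be the $p$-adic completion of $X_{\cO_C}$, and let $\nu$ be the projection from the pro-\'etale site of its generic fiber to $\fX_{\text{\'et}}=Y_{\text{\'et}}$. By \cite[3.5.13]{Huber} and \cite[3.17]{Scholze}, we have $R\nu_*\Z/p^m=R\psi\,\Z/p^m$. Put $A\Omega=L\eta_\mu R\nu_*\mathbb A_{\mathrm{inf}}$ and $R\Gamma_{\Ainf}=R\Gamma(Y,A\Omega)$.

\begin{theorem}[{\cite[2.3, 3.17--3.20, 4.2, 4.11, 4.17, 4.20, 5.43, 7.4]{CK}}]\label{thm:CK}
\leavevmode
\begin{enumerate}
\item $R\Gamma_{\Ainf}$ is perfect. Its cohomology groups are Breuil--Kisin--Fargues modules; in particular they are finitely presented, and free after inverting $p$.
\item The map $\Z_p\to\mathbb A_{\mathrm{inf}}$ induces $R\Gamma(X_{\ol K},\Z_p)\otimes\Ainf[1/\mu]\simeq R\Gamma_{\Ainf}[1/\mu]$, and $R\Gamma_{\Ainf}\otimes^LW(k)\simeq R\Gamma_{\mathrm{crys}}(Y/W(k))$.
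\item Identify $\Ainf/\txi$ with $\cO_C$ by $\theta\circ\varphi^{-1}$. Then $\cH^\bullet(A\Omega/\txi)$, with the Bockstein differential, is the log de Rham algebra $\Omega^\bullet_{\fX,\log}$ of $\fX$ over $\cO_C$.
\item Let $\mathfrak U$ be affine and \'etale over $\fX$, with semistable coordinates. There is a map $L\to R\Gamma(\mathfrak U_C,\mathbb A_{\mathrm{inf}})$, from a continuous group cohomology complex, which becomes an isomorphism under $L\eta_\mu$ and whose cone has cohomology killed by $W(\fm)$. The groups $H^i(L/\mu)$ are $p$-torsion-free, and $H^i(L/(\mu,p^m))$ has no nonzero element killed by $W(\fm)$.
\end{enumerate}
\end{theorem}

We need actual complexes. The pro-\'etale topos is coherent \cite[3.12]{Scholze}, so it has enough points. For an abelian sheaf $\mathcal F$, let $G(\mathcal F)$ be $\nu_*$ of its Godement resolution. This complex represents $R\nu_*\mathcal F$, and each of its terms is an exact functor of $\mathcal F$. Set
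\[
\cZ_m=G(\Z/p^m),\qquad \cK_m=G\bigl(W_m(\widehat\cO^{+\flat})\bigr),\qquad A_m=\eta_\mu\cK_m .
\]
The terms of $\cK_m$ have no $\mu$-torsion, and $\varphi$ is a semilinear automorphism of $\cK_m$.

\begin{lemma}\label{lem:modp}
The natural map $A\Omega/p^m\to A_m$ is an isomorphism in the derived category.
\end{lemma}

\begin{proof}
Since $L\eta_\mu$ commutes with sheafification, we may work on $\mathfrak U$ as in Theorem \ref{thm:CK}(4). The map $(L\eta_\mu L)/p^m\to L\eta_\mu(L/p^m)$ is an isomorphism after inverting $\mu$. Modulo $\mu$ it is the map of Bockstein complexes $H^\bullet(L/\mu)/p^m\to H^\bullet(L/(\mu,p^m))$ \cite[6.12]{BMS1}. This is an isomorphism because $H^\bullet(L/\mu)$ is $p$-torsion-free.

It remains to show that $L\eta_\mu$ inverts the map $L_1\to L_2$, where $L_1=L/p^m$ and $L_2=R\Gamma(\mathfrak U_C,\mathbb A_{\mathrm{inf}})/p^m$. We argue as in \cite[\S5]{Bhatt}. Let $Q$ be the cone. The ideal $W_m(\fm)$ is idempotent and contains $\mu$, and it kills $H^*(Q)$ and $H^*(Q/\mu)$. So the connecting maps $H^i(Q/\mu)\to H^{i+1}(L_1/\mu)$ vanish. The Bockstein $H^{i-1}(Q/\mu)\to H^i(Q)$ is onto, so the connecting maps $H^i(Q)\to H^{i+1}(L_1)$ vanish too. Thus $H^i(L_1)\subset H^i(L_2)$ and $H^i(L_1/\mu)\subset H^i(L_2/\mu)$. If $z\in H^i(L_2)$, then $\mu z$ lies in $H^i(L_1)$ and dies in $H^i(L_1/\mu)$, so $\mu z\in\mu H^i(L_1)$. Hence $H^i(L_1)\to H^i(L_2)$ is bijective modulo the elements killed by $\mu$. We conclude by \cite[6.4]{BMS1}.
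\end{proof}

These isomorphisms respect $\varphi$ and change of $m$. In particular $\cH^i(A_m/\txi)=\Omega^i_{\fX,\log}/p^m$.

\subsection{The Nygaard filtration}\label{ss:nygaard}

Write $A=A_m$. We have $\varphi(A)=\eta_{\varphi(\mu)}\cK_m=\eta_{\txi}A$. So $A$ behaves like a saturated Dieudonn\'e complex \cite{BLM}, with $\txi$ in place of $p$. Explicitly, $F=\txi^{-i}\varphi$ maps $A^i$ bijectively onto $\{x\in A^i:\partial x\in\txi A^{i+1}\}$. Define $V\colon A^i\to A^i$ by $FV=\txi$. Then
\begin{equation}\label{eq:FV}
FV=\txi,\qquad VF=\xi,\qquad \partial F=\txi F\partial,\qquad F\partial V=\partial .
\end{equation}

\begin{definition}
For $j\ge0$ put $N^jA=\{x\in A:\varphi(x)\in\txi^jA\}$ and $\varphi_j=\txi^{-j}\varphi$. Let $\iota\colon N^jA\to A$ be the inclusion, and set
\[
S_m(j)=\fib\bigl(\varphi_j-\iota\colon N^jA_m\to A_m\bigr).
\]
\end{definition}

For $i\ge j$ we have $N^jA^i=A^i$ and $\varphi_j=\txi^{i-j}F$. For $i<j$ we have $N^jA^i=\xi^{j-i-1}VA^i$ and $\varphi_j(\xi^{j-i-1}Vx)=x$. It follows that $\varphi_j$ induces a semilinear isomorphism of complexes
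\begin{equation}\label{eq:gr}
N^jA/N^{j+1}A\ \xrightarrow{\ \sim\ }\ \tau^{\le j}(A/\txi).
\end{equation}

\begin{lemma}\label{lem:perfect}
The complexes $R\Gamma(Y,N^jA_1)$ are perfect over $O$. For $m\ge2$, the maps $S_1(j)\xrightarrow{p^{m-1}}S_m(j)\to S_{m-1}(j)$ form a fiber sequence.
\end{lemma}

\begin{proof}
We show by induction on $j$ that $R\Gamma(Y,N^jA_1)$ is perfect and that $N^jA_1\to N^jA_m\to N^jA_{m-1}$ is a fiber sequence. For $j=0$ this follows from Lemma \ref{lem:modp}. For the inductive step use \eqref{eq:gr}. The complexes $R\Gamma(Y,\Omega^i_{\fX,\log}/p)$ are perfect over $\cO_C/p$, hence over $O$. The sequence $A_1/\txi\to A_m/\txi\to A_{m-1}/\txi$ is short exact on cohomology sheaves, so it remains a fiber sequence after truncation.
\end{proof}

\subsection{Reduction to the special fiber}

In this subsection $m=1$, and a bar denotes $-\otimes_Ok$. The terms of $A$ and $N^jA$ are torsion-free over the valuation ring $O$, so this tensor product is derived. Put $\ol S(j)=\fib(\varphi_j-\iota\colon\ol{N^jA}\to\ol A)$.

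The sheaves $\cH^i(A/\txi)$ are flat over $O/\txi$, so $\cH^i(\ol A)=\cH^i(A/\txi)\otimes k=\omega^i$. The cocycles of $A/\txi$ are the images of $F$, and $\partial=F\partial V$. Hence the cocycles of $\ol A$ are $F\ol A$. As $FV=VF=0$ on $\ol A$, we get from \eqref{eq:FV} that for local sections $x$ of $\ol A$,
\begin{equation}\label{eq:V}
\partial Vx=0\ \Longrightarrow\ \partial x=0\ \Longrightarrow\ Vx=0 .
\end{equation}
The map $A^i\to\cH^i(A/\txi)$, $x\mapsto[Fx]$, is onto with kernel $VA^i+\partial VA^{i-1}$. By \eqref{eq:FV} it carries $\partial$ to the Bockstein. It therefore induces a surjection of complexes
\[
\rho\colon\ol A\to\omega^\bullet,\qquad \ker\rho=V\ol A+\partial V\ol A .
\]

\begin{lemma}\label{lem:cartier}
For $x\in\ol A^i$ we have $\rho(Fx)\equiv\Car^{-1}\rho(x)$ modulo $B\omega^i$.
\end{lemma}

\begin{proof}
The claim is that $\cH^i(\rho)\colon\omega^i=\cH^i(\ol A)\to\cH^i(\omega^\bullet)$ equals $\Car^{-1}$. The target is isomorphic to a vector bundle on the reduced scheme $Y$. So we may check this on the dense smooth locus, using invertible coordinates $T_s$.

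There $A\Omega$ is the $q$-de Rham complex. More precisely, it is $\eta_\mu$ of a Koszul complex which maps $\varphi$-equivariantly to $R\Gamma(\mathfrak U_C,\mathbb A_{\mathrm{inf}})$ \cite[\S9.2]{BMS1}, and
\[
F(f\,d\log T_I)=\varphi(f)\,d\log T_I
\]
(cf.\ \cite[\S10]{BMS2}). The isomorphism of Theorem \ref{thm:CK}(3) sends $[\varphi(f)]$ to $\theta(f)$. It sends $[d\log T_s]$ to $d\log T_s$, because the Bockstein of $[\varphi(T_s)]$ is $[\varphi(T_s)\,d\log T_s]$. By multiplicativity, $\rho(f\,d\log T_I)=\ol f\,d\log T_I$, where $\ol f\in\cO_Y$ is the reduction of $\theta(f)$. Since $\ol{\varphi(f)}=\ol f^{\,p}$, the claim follows.
\end{proof}

\begin{proposition}\label{prop:special}
There is a quasi-isomorphism $\ol S(j)\simeq\omega^j_{\log}[-j]$.
\end{proposition}

\begin{proof}
Modulo $\fm$, the map $\iota$ vanishes in degrees $\le j-2$, where $\varphi_j$ is bijective. The map $\varphi_j$ vanishes in degrees $>j$, where $\iota$ is bijective. We discard these degrees and identify $N^jA^{j-1}$ with $A^{j-1}$ through $V$. Then $\ol S(j)$ is quasi-isomorphic to the complex
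\[
\ol A^{j-1}\longrightarrow\ol A^{j-1}\oplus\ol A^j\longrightarrow\ol A^j,
\qquad z\mapsto(z-Vz,\partial Vz),\quad (a,b)\mapsto Fb-b-\partial a,
\]
in degrees $j-1,j,j+1$. By Lemma \ref{lem:cartier}, the map $(a,b)\mapsto\rho(b)$ in degree $j$ and the map $\rho$ in degree $j+1$ define a surjection onto
\[
\bigl[\Car^{-1}-1\colon\omega^j\to\omega^j/B\omega^j\bigr][-j]\simeq\omega^j_{\log}[-j].
\]
Its kernel is
\[
\ol A^{j-1}\longrightarrow\ol A^{j-1}\oplus(V\ol A^j+\partial V\ol A^{j-1})\longrightarrow V\ol A^j+\partial\ol A^{j-1},
\]
and we check that this is exact. The second map is onto because $FV=0$. The first is injective by \eqref{eq:V}. Let $(a,Vx+\partial Vy)$ be a cocycle. After subtracting the image of $y$ we may assume $y=0$. Then $Vx=-\partial a$, so $\partial Vx=0$, and $Vx=0$ by \eqref{eq:V}. Hence $\partial a=0$ and $Va=0$, so $(a,0)$ is the image of $a$.
\end{proof}

\subsection{Comparison with vanishing cycles}

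\begin{proposition}\label{prop:comparison}
Multiplication by $\mu^j$ identifies $\tau^{\le j}\cZ_m$ with the kernel of $\varphi_j-\iota\colon N^jA_m\to A_m$, and this map is surjective. In particular $S_m(j)\simeq\tau^{\le j}R\psi\,\Z/p^m$.
\end{proposition}

\begin{proof}
We drop the index $m$. For $a\in\Z$ put $\cK(a)=\mu^a\cK$ and $\cK'(a)=\cK(a)\cap\varphi^{-1}\cK(a)$, inside $\cK[1/\mu]$. Thus $\cK'(a)$ is $\mu^a\cK$ for $a\ge0$ and $\varphi^{-1}(\mu)^a\cK$ for $a\le0$. We claim that
\begin{equation}\label{eq:AS}
\varphi-1\colon\cK'(a)\to\cK(a)\quad\text{is}\quad
\begin{cases}\text{bijective}& \text{if } a\ge1,\\ \text{onto with kernel }\cZ& \text{if } a\le0.\end{cases}
\end{equation}
Since $G$ is termwise exact, it suffices to prove the same statement for pro-\'etale sheaves. By d\'evissage we may take $m=1$. For $a\ge1$, the inverse on an affinoid perfectoid is $-\sum_{r\ge0}\varphi^r$. For $a\le0$, the equation $x^p-x=y$ with $y\in\mu^a\widehat\cO^{+\flat}$ has a solution on a finite \'etale cover, and $\mu^{-a/p}x$ is integral over $\widehat\cO^{+\flat}$. This proves \eqref{eq:AS}. In particular $\cZ\cap\mu\cK=0$.

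After division by $\mu^j$, the map $\varphi_j-\iota$ in degree $i$ becomes
\[
\varphi-1\colon\{x\in\cK'(i-j)^i:\partial x\in\cK'(i+1-j)\}\to\{y\in\cK(i-j)^i:\partial y\in\cK(i+1-j)\}.
\]
By \eqref{eq:AS} its kernel is $\tau^{\le j}\cZ$. Given $y$ in the target, choose locally $x\in\cK'(i-j)$ and $x'\in\cK'(i+1-j)$ with $(\varphi-1)x=y$ and $(\varphi-1)x'=\partial y$. Then $\partial x-x'\in\cZ$. If $i<j$, then $\cZ\subset\cK'(i+1-j)$. If $i>j$, then $\partial x-x'\in\cZ\cap\mu\cK=0$. In both cases $x$ lies in the source.

The cokernel of $\varphi_j-\iota$ is therefore concentrated in degree $j$. There it equals
\[
Q_m=A^j/(F-1)A^j=\cH^{j+1}(S_m(j)),
\]
and $\partial A^{j-1}\subset(F-1)A^j$.

Suppose $m=1$. A local section $x$ of $\fm A^j$ satisfies $F^rx\in\mu^{j+1}\cK^j$ for large $r$. By \eqref{eq:AS}, $F-1$ is onto on the subsheaf $\mu^{j+1}\cK^j$ of $A^j$. As $x\equiv F^rx$ modulo $(F-1)A^j$, the subsheaf $\fm A^j$ dies in $Q_1$. So
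\[
Q_1=\ol A^j/\bigl((F-1)\ol A^j+\partial\ol A^{j-1}\bigr)=\cH^{j+1}(\ol S(j)),
\]
which vanishes by Proposition \ref{prop:special}. By Lemma \ref{lem:perfect} and induction, $Q_m=0$ for all $m$.
\end{proof}

\begin{corollary}\label{cor:flat}
For all $j,m,m'$, the sequence
\[
0\to R^j\psi\,\Z/p^{m'}\to R^j\psi\,\Z/p^{m+m'}\to R^j\psi\,\Z/p^m\to0
\]
is exact.
\end{corollary}

\begin{proof}
We have $\cH^{j+1}(S_1(j))=0$. By Lemma \ref{lem:perfect}, the reduction maps are therefore onto in every degree $j$, and the long exact sequence breaks up.
\end{proof}

\section{Two finiteness criteria}

In this section we prove the Nakayama lemma for additive polynomials. We then express the Hodge--Witt property as a finiteness condition on logarithmic forms.

\subsection{Complexes of additive polynomials}

Let $O\{\sigma\}$ and $k\{\sigma\}$ be the rings of additive polynomials, where $\sigma(x)=x^p$. The ring $k\{\sigma\}$ is left and right Euclidean. Let $\Delta$ be its skew field of fractions.

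A nonzero element of $k\{\sigma\}$ acts on $k$ surjectively with finite kernel. So $\Delta$ acts on $k$ in the Serre quotient $\mathrm{Ab}/\mathrm{fin}$ of abelian groups by finite groups. The resulting functor $\Delta^r\mapsto k^r$ is exact and kills no nonzero object. Hence a complex of matrices over $k\{\sigma\}$ has finite cohomology on $k$-points in a given degree if and only if it is exact over $\Delta$ in that degree.

Call a square matrix over $O\{\sigma\}$ \emph{regular} if its reduction is invertible over $\Delta$.

\begin{lemma}\label{lem:regular}
A regular $r\times r$ matrix has finite kernel on $O^r$. It maps $O^r$ onto $O^r$ and $\fm^{\oplus r}$ onto $\fm^{\oplus r}$.
\end{lemma}

\begin{proof}
The matrix defines a morphism $f\colon\mathbb A^r_O\to\mathbb A^r_O$ whose special fiber is an isogeny of $\mathbb G_{a,k}^r$. By the fiberwise criterion, $f$ is flat at every point of the special fiber. Let $y\in O^r$. The closed fiber of $f^{-1}(y)$ is finite and nonempty. Since $O$ is henselian, the local ring of $f^{-1}(y)$ at a point of this fiber is a nonzero finite flat $O$-algebra. Since $C^\flat$ is algebraically closed, such an algebra has at least one, and only finitely many, $O$-algebra maps to $O$. So the equation $f(x)=y$ has finitely many solutions in $O^r$, and every solution modulo $\fm$ lifts.
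\end{proof}

\begin{proposition}\label{prop:nakayama}
Let $L$ be a bounded complex of groups $O^{r_n}$ whose differentials are matrices over $O\{\sigma\}$. Let $\ol L$ be its reduction, with terms $k^{r_n}$. Then all $H^n(L)$ are finite if and only if all $H^n(\ol L)$ are finite.
\end{proposition}

\begin{proof}
Suppose that $\ol L$ is exact over $\Delta$ in degrees $>n$. Working over $\Delta$, choose a set $J_n$ of coordinates in degree $n$ whose span is complementary to $\ker\partial^n$. For $s>n$, choose a set $I_s$ of coordinates onto which $\operatorname{im}\partial^{s-1}$ projects isomorphically, and let $J_s$ be its complement. The span of $J_s$ is complementary to $\operatorname{im}\partial^{s-1}=\ker\partial^s$. So for every $s\ge n$ the block
\[
\delta_s\colon O^{J_s}\to O^{I_{s+1}}
\]
of $\partial^s$ is regular. By Lemma \ref{lem:regular} it is an isomorphism in $\mathrm{Ab}/\mathrm{fin}$.

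Let $s>n$. Since $\delta_{s-1}$ is onto, every class in $H^s(L)$ is represented by a cocycle in $O^{J_s}$. Such a cocycle lies in the finite group $\ker\delta_s$. Hence $H^s(L)$ is finite for $s>n$. Taking $n$ very negative proves one implication.

For the converse, suppose that some $H^n(\ol L)$ is infinite, and take $n$ maximal. Let $\ol x\in\ol L^n$ be a cocycle, and lift it to $x\in L^n$. The coordinates of $\partial x$ lie in $\fm$. By Lemma \ref{lem:regular} we can change $x$ by an element of $\fm^{\oplus J_n}$ so that $\partial x\in O^{J_{n+1}}$. Then $\partial x\in\ker\delta_{n+1}$. Thus the group
\[
\{x\in L^n:\partial x\in\ker\delta_{n+1}\cap\fm^{\oplus J_{n+1}}\}
\]
surjects onto the cocycles of $\ol L^n$. It contains the cocycles of $L^n$ with finite index. So $H^n(L)\to H^n(\ol L)$ has finite cokernel, and $H^n(L)$ is infinite.
\end{proof}

\begin{lemma}\label{lem:coker}
Let $N$ and $M$ be $O$-modules, with $M$ finitely generated. Let $f\colon N\to M$ be the difference of a Frobenius-semilinear map and a linear map. If the cokernel of $f$ is finite, then it is zero.
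\end{lemma}

\begin{proof}
Choose a surjection $O^r\to M$, generators of its kernel, and generators of $N$. This presents the cokernel of $f$ as the cokernel of a map $O^{\oplus I}\to O^r$ given by a matrix over $O\{\sigma\}$. Suppose that the reduced matrix has rank $<r$ over $\Delta$. Then a nonzero row vector over $k\{\sigma\}$ kills all its columns, and it defines a surjection from the cokernel of $f$ onto $k$. This contradicts finiteness. So some $r$ columns form a regular matrix, and Lemma \ref{lem:regular} applies.
\end{proof}

\subsection{The Hodge--Witt condition}

\begin{proposition}\label{prop:HW}
$Y$ is Hodge--Witt if and only if $H^a(Y,\omega^j_{\log})$ is finite for all $a$ and $j$.
\end{proposition}

For smooth $Y$ this is part of the theory in \cite[Chapter IV]{IR}. The following direct argument covers the log case.

\begin{proof}
We use these standard properties of $W_n\omega^\bullet$ \cite[\S4]{HK}: the usual relations among $F$, $V$ and $d$ hold; $F$ lifts $\Car^{-1}$; $p$ is injective on the pro-object; and the restriction $W_{n+1}\omega^i\to W_n\omega^i$ is onto with kernel $V^n\omega^i+dV^n\omega^{i-1}$. In particular $FW_2\omega^i=Z\omega^i$.

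Put $Z_0^i=\omega^i$ and $B_0^i=0$, and let $Z_{n+1}^i$ and $B_{n+1}^i$ be the preimages of $Z_n^i$ and $B_n^i$ under $\Car\colon Z\omega^i\to\omega^i$. As in \cite[I.3.11]{Il79}, there are isomorphisms
\[
F^n\colon W_{n+1}\omega^i/VW_n\omega^i\xrightarrow{\sim}Z_n^i,\qquad
F^{n-1}d\colon W_n\omega^i/FW_{n+1}\omega^i\xrightarrow{\sim}B_n^{i+1},
\]
which carry restriction to $\Car$. To see this, use induction on $n$. On the left-hand sides the kernels of restriction consist of the classes $dV^nx$ and $V^{n-1}x$ respectively. These map to $dx$, and they vanish when $x=Fy$ is closed. So they are identified with the kernel of $\Car$.

Let $\zeta_i=R\varprojlim_nR\Gamma(Y,Z_n^i)$ and $\beta_i=R\varprojlim_nR\Gamma(Y,B_n^i)$. The cones of $V$ and $F$ on $R\Gamma(Y,W\omega^i)$ are $\zeta_i$ and $\beta_{i+1}$. The cone of $\beta_i\to\zeta_i$ is $R\Gamma(Y,\omega^i)$. Moreover $R\Gamma(Y,W\omega^i)$ is derived $p$-complete, and $p=FV$. Therefore $Y$ is Hodge--Witt if and only if every $\zeta_j$ has finite-dimensional cohomology.

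Now fix $j$. There are exact sequences
\begin{gather*}
0\to\omega^j_{\log}\to Z\omega^j\xrightarrow{1-\Car}\omega^j\to0,\\
0\to Z_n^j\xrightarrow{z\mapsto(\Car^{n-s}z)_s}\prod_{s=1}^nZ\omega^j\xrightarrow{(z_s)\mapsto(z_s-\Car z_{s+1})}\prod_{s=1}^{n-1}\omega^j\to0 .
\end{gather*}
After choosing bases, $1-\Car\colon H^a(Y,Z\omega^j)\to H^a(Y,\omega^j)$ is a finite matrix $\Phi_a$ over the twisted polynomial ring $k\{\sigma^{-1}\}$. Let this ring act on $k^\N$, with $k$ acting diagonally and $(\sigma^{-1}u)_s=u_{s+1}^{1/p}$. The action is linear for the $k$-structure $\lambda\cdot(u_s)=(\lambda^{p^s}u_s)$, which is the one coming from $W\omega^j/V$.

By the first sequence, $H^*(Y,\omega^j_{\log})$ is finite if and only if every $\Phi_a$ has finite kernel and cokernel on $k$. By the limit of the second, $H^*(\zeta_j)$ is finite-dimensional if and only if every $\Phi_a$ has finite-dimensional kernel and cokernel on $k^\N$.

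The ring $k\{\sigma^{-1}\}$ is left and right Euclidean, so row and column operations make $\Phi_a$ diagonal. A nonzero element of degree $r$ is onto on $k$ with finite kernel, and onto on $k^\N$ with kernel of dimension $r$. So both conditions say that each $\Phi_a$ is square and has no zero entry on the diagonal.
\end{proof}

\section{Proof of the degeneration criterion}

In this section we prove Theorems \ref{thm:main} and \ref{thm:exact}.

\subsection{Finiteness of the $E_2$-terms}

\begin{proposition}\label{prop:finite}
Fix $j\ge0$. The groups $H^*(Y,\tau^{\le j}R\psi\,\Z/p)$ are all finite if and only if the groups $H^*(Y,\omega^j_{\log})$ are all finite.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:perfect}, we can represent $R\Gamma(Y,N^jA_1)$ and $R\Gamma(Y,A_1)$ by bounded complexes of finite free $O$-modules. We represent $\iota$ by a linear chain map and $\varphi_j$ by a Frobenius-semilinear one. The fiber $L$ of their difference is a complex as in Proposition \ref{prop:nakayama}. By Proposition \ref{prop:comparison} it computes $R\Gamma(Y,\tau^{\le j}R\psi\,\Z/p)$.

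The field $k$ is the filtered colimit of the rings $O/\pi$ with $0\ne\pi\in\fm$, so $R\Gamma(Y,-)$ commutes with $-\otimes^L_Ok$. Hence $\ol L$ computes $R\Gamma(Y,\ol S(j))$, which is $R\Gamma(Y,\omega^j_{\log})[-j]$ by Proposition \ref{prop:special}. Now apply Proposition \ref{prop:nakayama}.
\end{proof}

\begin{corollary}\label{cor:finite}
For any $m\ge1$, the groups $E_2^{a,b}(m)$ are all finite if and only if $Y$ is Hodge--Witt.
\end{corollary}

\begin{proof}
For $m=1$, combine Propositions \ref{prop:finite} and \ref{prop:HW}. By Corollary \ref{cor:flat}, finiteness for $m=1$ implies finiteness for all $m$. The converse follows from the resolution
\[
0\to R^b\psi\,\Z/p\to R^b\psi\,\Z/p^m\xrightarrow{p}R^b\psi\,\Z/p^m\xrightarrow{p^{m-1}}R^b\psi\,\Z/p^m\xrightarrow{p}\cdots,
\]
which is exact by the same corollary.
\end{proof}

\subsection{The differentials}

In this subsection $Y$ is Hodge--Witt. Put
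\[
T^n_{j,m}=H^n(Y,\tau^{\le j}\cZ_m),\qquad N^n_{j,m}=H^n(Y,N^jA_m),\qquad M^n_m=H^n(Y,A_m).
\]
We allow $m=\infty$, by applying $R\varprojlim_m$ before taking $H^n$. Then $M^n_\infty=H^n(R\Gamma_{\Ainf})$.

By Corollary \ref{cor:flat}, the reduction modulo $p^m$ of $\mathbf T_j=R\varprojlim_mR\Gamma(Y,\tau^{\le j}\cZ_m)$ is $R\Gamma(Y,\tau^{\le j}\cZ_m)$. So $\mathbf T_j$ is a perfect complex over $\Z_p$, by Corollary \ref{cor:finite}. In particular all $T^n_{j,m}$ are finitely generated over $\Z_p$. All $M^n_m$ are finitely presented over $\Ainf$, by Theorem \ref{thm:CK}(1) and the coherence of $W_m(O)$ \cite[3.24]{BMS1}. Let
\[
\kappa^n_{j,m}=\ker\bigl(T^n_{j,m}\to H^n(X_{\ol K},\Z/p^m)\bigr),\qquad\text{where }\Z/p^\infty:=\Z_p .
\]

\begin{proposition}\label{prop:inject}
For $1\le m\le\infty$, the sequence
\[
0\to T^n_{j,m}\to N^n_{j,m}\xrightarrow{\varphi_j-\iota}M^n_m\to0
\]
is exact. The map $\iota$ is injective on $T^n_{j,m}$, and it carries $\kappa^n_{j,m}$ into the $\mu^n$-torsion of $M^n_m$.
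\end{proposition}

\begin{proof}
By Proposition \ref{prop:comparison}, the cokernel of $\varphi_j-\iota$ embeds in $T^{n+1}_{j,m}$, so it is finitely generated over $\Z_p$. Its reduction modulo $p$ vanishes, by Lemma \ref{lem:coker} applied to $N^n_{j,m}/p\to M^n_m/p$. So the cokernel is zero for all $n$, which gives the exact sequence.

The kernel of $\iota$ on $T^n_{j,m}$ is $\ker\iota\cap\ker\varphi_j$. This is an $\Ainf$-module that is finitely generated over $\Z_p$. Its reduction modulo $p$ is a finite group and a vector space over $\ol{\mathbb F}_p\subset O$. So it is zero.

The composite $\tau^{\le j}\cZ_m\to A_m\subset\cK_m$ is $\mu^j$ times the inclusion. Hence $\iota(\kappa^n_{j,m})$ dies in $H^n(Y,\cK_m)$. Multiplication by $\mu^n$ defines a map $\tau^{\le n}\cK_m\to A_m$, compatibly in $m$. Therefore the kernel of $M^n_m\to H^n(Y,\cK_m)$ is killed by $\mu^n$, also for $m=\infty$.
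\end{proof}

For finite $m$ there is an exact sequence
\[
T^n_{j-1,m}\to T^n_{j,m}\to E_2^{n-j,j}(m)\to T^{n+1}_{j-1,m}\to T^{n+1}_{j,m}.
\]
The cokernel of the first map surjects onto $E_\infty^{n-j,j}(m)$, and the kernel of this surjection is a quotient of $\kappa^n_{j,m}$. The kernel of the last map lies in $\kappa^{n+1}_{j-1,m}$. Thus
\begin{equation}\label{eq:count}
\#E_2^{n-j,j}(m)\ \le\ \#E_\infty^{n-j,j}(m)\cdot\#\kappa^n_{j,m}\cdot\#\kappa^{n+1}_{j-1,m}.
\end{equation}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (3) implies (2). If (2) holds, then the $E_2$-terms are finite because the abutment is finite. So (1) holds, by Corollary \ref{cor:finite}.

Assume (1). The $E_2$-terms are finite by Corollary \ref{cor:finite}. The module $M^n_\infty[1/p]$ is free, so Proposition \ref{prop:inject} shows that $\kappa^n_{j,\infty}$ is torsion. Thus the map of perfect complexes $\mathbf T_j\to R\Gamma(X_{\ol K},\Z_p)$ is injective on rational cohomology. It therefore has a left inverse up to multiplication by some $p^c$. Reducing modulo $p^m$, we see that $p^c$ kills every $\kappa^n_{j,m}$. The number of generators of $T^n_{j,m}$ is bounded in $m$, so the order of $\kappa^n_{j,m}$ is bounded too. Only finitely many pairs $(n,j)$ contribute, and \eqref{eq:count} gives (3).
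\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
If \eqref{eq:ss} degenerates, then $Y$ is Hodge--Witt by Theorem \ref{thm:main}. For the converse, by Proposition \ref{prop:inject} and \eqref{eq:count}, it suffices to show that \eqref{eq:length} forces $M=M^n_m$ to have no $\mu$-torsion.

Let $M_t=M[\mu^\infty]$ and $M'=M/M_t$. By coherence, $M$ is a successive extension of finitely presented $O$-modules. So $M_t$ is killed by a fixed power of $\mu$, and $M_t$ and $M'$ are finitely presented.

The ring $W_m(k)$ is the filtered colimit of the rings $W_m(O)/[\pi]$ with $0\neq\pi\in\fm$. It therefore has Tor-dimension $\le1$ over $W_m(O)$, and $\mathrm{Tor}_1(M',W_m(k))=0$. Together with Theorem \ref{thm:CK}(2), this gives
\[
\length H^n_{\mathrm{crys}}(Y/W_m(k))\ \ge\ \length\bigl(M_t\otimes W_m(k)\bigr)+\length\bigl(M'\otimes W_m(k)\bigr).
\]
By semicontinuity of length \cite[4.14]{BMS1}, the last term is at least the length of $M[1/\mu]$ over $W_m(C^\flat)$. That length is the length of $H^n(X_{\ol K},\Z/p^m)$. So \eqref{eq:length} implies $M_t\otimes W_m(k)=0$, and $M_t=0$ by Nakayama's lemma.

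It remains to verify \eqref{eq:length} in the two cases. Integral crystalline and \'etale cohomology have the same ranks, so it is enough to compare their torsion. If the first is torsion-free, so is the second \cite[7.9]{CK}. If $X$ is smooth and $ne<p-1$, then $H^n_{\mathrm{crys}}(Y/W(k))\cong H^n(X_{\ol K},\Z_p)\otimes W(k)$ as modules, by Min's theorem \cite{Min}. When $e\cdot\dim Y<p-1$ this covers all $n\le\dim Y$. Poincar\'e duality on each connected component gives the remaining degrees.
\end{proof}

\begin{example}\label{ex:BMS}
Assumption \eqref{eq:length} cannot be dropped. Let $X$ be the smooth projective threefold over $\Z_2$ constructed in \cite[\S2.1]{BMS1}. Its special fiber $Y$ is the product of an ordinary elliptic curve and an Enriques surface with an \'etale K3 cover. Both factors are ordinary, so $Y$ is ordinary, and hence Hodge--Witt. The K3 cover defines a class in $H^1(Y,\Z/2)$ that does not lift to $\Z/4$, so its Bockstein in $E_2^{2,0}(1)$ is nonzero. By \cite[2.2]{BMS1}, $H^2(X_{\ol K},\Z_2)$ is torsion-free, so this Bockstein dies in the abutment. Therefore $d_2\colon E_2^{0,1}(1)\to E_2^{2,0}(1)$ is nonzero.
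\end{example}

\section{The filtration on \'etale cohomology}\label{sec:fil}

In this section $Y$ is Hodge--Witt, and we prove Theorem \ref{thm:fil}. Fix $n$ and $j$, and write $M=M^n_\infty$. By \cite[\S\S6, 8, 9]{CK}, the representation $H$ is semistable. Moreover, the identification $M[1/p\mu]=H\otimes\Ainf[1/p\mu]$ carries $M\otimes\BdR^+$ to the lattice
\[
\Xi=D_{\mathrm{dR}}(H)\otimes_K\BdR^+\subset H\otimes\BdR .
\]
Inside $H\otimes\Ainf[1/p\mu]$, let $P$ be $\mu^{-j}$ times the image of $M$. Let $P_0\subset P$ be $\mu^{-j}$ times the image of $\iota(N^n_{j,\infty})$. Then $\varphi(P)\subset\txi^{-j}P$. By Proposition \ref{prop:inject},
\begin{equation}\label{eq:onto}
(\varphi-1)P_0=P,\qquad P_0[1/p]^{\varphi=1}=\Fil_jH .
\end{equation}
Since $\varphi(P_0)\subset P$ and $\varphi^{-1}(\mu)$ is a unit of $\BdR^+$, we also have $P_0\subset H\otimes\BdR^+$.

\subsection{Two vector bundles on the Fargues--Fontaine curve}

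Put $\Xi_0=t^{-j}\Xi\cap(H\otimes\BdR^+)$. Let $\cE_0\subset\cE$ be the modifications of the trivial bundle $H\otimes\cO$ at infinity given by the lattices $\Xi_0\subset t^{-j}\Xi$. Thus
\[
H^0(\cE)=(H\otimes B_e)\cap t^{-j}\Xi,\qquad H^0(\cE_0)=H\cap t^{-j}\Xi .
\]

\begin{lemma}\label{lem:H0}
We have $H^0(\cE_0)=\Fil_jH$.
\end{lemma}

\begin{proof}
Finite free Breuil--Kisin--Fargues modules embed fully faithfully into pairs consisting of a $\Z_p$-lattice and a $\BdR^+$-lattice \cite[4.28, 4.29]{BMS1}. The module $\mu^j\Ainf$ corresponds to $(\Z_p,t^j\BdR^+)$, and $M$ is isogenous to a free module \cite[4.13]{BMS1}. Hence $H\cap t^{-j}\Xi=H\cap P[1/p]$.

Let $P_1=\{x\in P[1/p]:\varphi(x)\in P[1/p]\}$. By \eqref{eq:onto},
\[
P_1/P_0[1/p]\cong(H\cap P[1/p])/\Fil_jH .
\]
The left side is a vector space over $W(\ol{\mathbb F}_p)[1/p]$, and the right side has finite dimension over $\Q_p$. So both vanish.
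\end{proof}

\begin{lemma}\label{lem:surj}
The map $H^0(\cE)\to t^{-j}\Xi/\Xi_0$ is surjective.
\end{lemma}

\begin{proof}
Write $\xi=a^2+pu$, where $a$ is a Teichm\"uller element and $u\in\Ainf^\times$. Put $w=a\xi/p$, and let $R$ be the $p$-adic completion of $\Ainf[w]=\Ainf[a^3/p]$. This ring is stable under $\varphi$. It maps to $A_{\max}$, the completion of $\Ainf[a^2/p]$, and hence to $\BdR^+$. Since $a^3\in pR$ and $2p>3$, the element $\txi/p=\varphi(u)+a^{2p}/p$ is a unit of $R$. Moreover $\varphi(w)^2=a^{2p}(\txi/p)^2\in pR$.

Consider the Banach space $\cM=P[1/p]\otimes_{\Ainf}R$ and its bounded subgroup $\Lambda=R\cdot P$. Frobenius acts on $\cM$, and $\varphi(\Lambda)\subset p^{-j}\Lambda$. Let $q\colon\cM\to t^{-j}\Xi/\Xi_0$ be the natural map. It is continuous and surjective, and it kills $P_0$. Choose $s\ge2j+2$ such that $q$ kills $w^s\Lambda$.

We have $R=\sum_{i<s}\Ainf w^i+w^sR$. So any $y\in\Lambda$ is a sum $y_1+y_2$ with $y_1\in p^{-s}P$ and $y_2\in w^s\Lambda$. By \eqref{eq:onto}, $y_1=(\varphi-1)x_1$ for some $x_1\in p^{-s}P_0$. Then
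\[
y=(\varphi-1)(x_1-y_2)+\varphi(y_2),\qquad x_1-y_2\in p^{-s}\Lambda\cap\ker q,\qquad\varphi(y_2)\in p\Lambda .
\]
Iterating and summing, we get $(\varphi-1)(\ker q)=\cM$. It follows that $q$ is surjective on $\cM^{\varphi=1}$. The map $\cM\to H\otimes A_{\max}[1/pt]$ sends $\cM^{\varphi=1}$ into $(H\otimes B_e)\cap t^{-j}\Xi$, which proves the lemma.
\end{proof}

\subsection{Slopes and Hodge weights}

\begin{proof}[Proof of Theorem \ref{thm:fil}]
Let $\lambda$ run over the slopes of $D=D_{\mathrm{st}}(H)$ and $h$ over its Hodge weights, with multiplicity. By \cite[Chapter 10]{FF}, the bundle $\cE$ is the one attached to the isocrystal $D$, twisted by $\cO(j)$. So its slopes are the numbers $j-\lambda$. The sheaf $\cE/\cE_0$ has length $\sum_{h\le j}(j-h)$.

Let $\cE^+\subset\cE$ be the part of slope $\ge0$, and put $\mathcal F=\cE^+\cap\cE_0$. We use the classification of bundles on the curve and the computation of their cohomology \cite[Chapter 8]{FF}. We have $H^0(\cE^+)=H^0(\cE)$ and $H^1(\cE^+)=0$. So Lemma \ref{lem:surj} gives $\cE^+/\mathcal F=\cE/\cE_0$ and $H^1(\mathcal F)=0$. Hence the slopes of $\mathcal F$ are $\ge0$. They are also $\le0$, because $\mathcal F\subset H\otimes\cO$. Thus $\mathcal F$ is trivial, and $H^0(\mathcal F)=\Fil_jH$ by Lemma \ref{lem:H0}. Comparing the ranks and degrees of $\mathcal F$ and $\cE^+$, we find
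\begin{equation}\label{eq:contact}
\dim\Fil_jH=\#\{\lambda\le j\},\qquad \sum_{\lambda\le j}(j-\lambda)=\sum_{h\le j}(j-h).
\end{equation}

The subrepresentation $\Fil_jH$ lies in $t^{-j}\Xi$, so its Hodge weights are $\le j$. By weak admissibility its slopes are $\le j$. By \eqref{eq:contact}, $D_{\mathrm{st}}(\Fil_jH)$ is then the whole part of $D$ of slope $\le j$. Its Newton and Hodge numbers agree, so the sum of $j-h$ over its Hodge weights is $\sum_{\lambda\le j}(j-\lambda)$. By the second equality in \eqref{eq:contact}, every Hodge weight $h<j$ of $H$ occurs in $\Fil_jH$ with full multiplicity. So the Hodge weights of $H/\Fil_jH$ are $\ge j$.

Applying this to $j$ and $j-1$ shows that $\gr_jH$ has Hodge weights in $\{j-1,j\}$. If $X$ is smooth, then $(\gr_jH)(j)$ is crystalline with Hodge--Tate weights in $\{0,1\}$. It comes from a $p$-divisible group by \cite[2.2.6]{Kisin}.
\end{proof}

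\begin{remark}
Taking second differences in $j$ in \eqref{eq:contact} shows that the Hodge numbers of $X_K$ are determined by the slopes of its Hodge--Witt special fiber. For smooth $X$, compare Yang's bounds on the Hodge polygons of liftings \cite{Yang}.
\end{remark}

\end{document}
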